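\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\def\<{\langle}
\def\>{\rangle}
\def\d{\,{\rm d}}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\Ent{\mathcal{S}}
\def\D{\mathcal{D}}

\begin{document}

\title{From the H-theorem to a maximum principle for the Boltzmann and Boltzmann-Nordheim equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bounded solutions of the space-homogeneous Boltzmann equation with hard potentials and of its bosonic version, without symmetry assumptions. We prove that the supremum of a solution of the classical equation never exceeds a fixed multiple of its initial value, with a constant independent of the datum and smaller than $15.1$ for hard spheres. For hard-sphere bosons, initial occupation numbers below $1/105$ give a unique global bounded solution, which converges to equilibrium without condensation.
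\end{abstract}

\section{Introduction}

Carleman \cite{Carleman} gave the first solution of the Cauchy problem for the Boltzmann equation in 1933, and his proof rests on a pointwise bound for the distribution function. In the same period, Nordheim \cite{Nordheim} and Uehling-Uhlenbeck \cite{UU} adapted the equation to quantum statistics. For bosons, pointwise bounds have a direct physical meaning, since their failure signals the onset of Bose-Einstein condensation; see \cite{Spohn}. We treat the two 3D space-homogeneous equations together, in the form
\begin{equation}\label{eq main}
\partial_t f=Q(f):=\int_{\R^3}\int_{\Sp}B\left[f'f'_*(1+\eps f+\eps f_*)-ff_*(1+\eps f'+\eps f'_*)\right]\d\sigma\d v_*,\qquad f(0)=f^0.
\end{equation}
The Boltzmann equation corresponds to $\eps=0$, and the Boltzmann-Nordheim equation to $\eps=1$. As usual $f_*=f(v_*)$, $f'=f(v')$ and $f'_*=f(v'_*)$, with
$$
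u=v-v_*,\qquad v'=\frac{v+v_*}{2}+\frac{|u|}{2}\sigma,\qquad v'_*=\frac{v+v_*}{2}-\frac{|u|}{2}\sigma.
$$
The kernel is that of hard potentials,
$$
B=|u|^\gamma\, b(\cos\theta),\qquad \cos\theta=\frac{u}{|u|}\cdot\sigma,\qquad 0<\gamma\leq1.
$$
\textit{Hard spheres} are the case $B=|u|/(4\pi)$, which is also the standard model for a dilute Bose gas.

Equation \eqref{eq main} has no maximum principle in the strict sense. When $\eps=0$, the indicator function of a ball relaxes to a Maxwellian almost three times as high. Collisions can therefore raise the density in velocity space, and one may ask whether a well-chosen datum makes them raise it by an arbitrarily large factor. For bosons, $f$ is the occupation number, and the question becomes: can a gas in which every state is sparsely occupied reach quantum degeneracy, and then condense, through its own collisions?

For the classical equation, Carleman's bound was extended to hard potentials by Arkeryd \cite{Arkeryd83}. Mouhot-Villani \cite{MV} developed the $L^p$ theory, and Gamba-Panferov-Villani \cite{GPV} proved the propagation of Maxwellian upper bounds; see also Alonso-Gamba-Taskovi\'c \cite{AGT}. Without angular cutoff, Silvestre \cite{Silvestre} obtained an $L^\infty$ estimate by evaluating the equation at a maximum point. The constants in these estimates depend on further information about the datum, such as its energy, its entropy or a weighted norm. Rescaling does not remove this dependence. Indeed, the ratio $\|f^0\|_{L^\infty}^{2/3}\big(\int f^0|v|^2\big)\big(\int f^0\big)^{-5/3}$ is invariant under the scalings of the equation, and it can be arbitrarily large.

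For bosons, most of the theory concerns isotropic solutions, for which Lu \cite{Lu00,Lu04} proved global existence in the sense of measures. Escobedo-Vel\'azquez \cite{EV15,EV14} showed that bounded isotropic solutions can blow up in finite time. Their criterion in \cite{EV15} is local in velocity, so a high temperature alone does not prevent blow-up. Without isotropy, Briant-Einav \cite{BE} proved local well-posedness. The work closest to ours is by Li-Lu \cite{LiLu}, who constructed global bounded anisotropic solutions by iterating the gain operator. Their smallness condition involves the mass, the energy and the third moment of the datum in addition to its supremum. To our knowledge, it has been open whether small occupation numbers alone are sufficient.

We answer both questions. The amplification of the supremum is bounded independently of the datum, and there is an absolute threshold of occupation below which bosons do not condense. The proof compares two lengths. Suppose that $f$ has mass $m$, that $f\leq M$, and that $f^0\leq M_0$. Busemann's intersection inequality from convex geometry bounds the gain term in terms of the length $(m/M)^{1/3}$. The monotonicity of the entropy bounds the collision frequency from below in terms of the length $(m/M_0)^{1/3}$. The energy appears in neither bound and the mass cancels, so the loss wins at level $M$ as soon as $M/M_0$ exceeds a fixed number.

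\subsection{Main results}

We write $\<v\>=(1+|v|^2)^{1/2}$ and $\|f\|_{L^1_k}=\int_{\R^3}|f|\<v\>^k\d v$. The uniform probability measure on $\Sp$ is denoted by $\mu$. For an angular kernel we set $\|b\|=\int_{\Sp}b\d\sigma$.

\begin{assumption}\label{assumption}
The datum and the kernel satisfy the following conditions.
\begin{itemize}
\item[1.] $f^0\in L^1_3\cap L^\infty(\R^3)$ is nonnegative, and $m:=\int_{\R^3}f^0>0$.
\item[2.] If $\eps=0$, then $0<\gamma\leq1$, $b\geq0$ and $0<\|b\|<\infty$.
\item[3.] If $\eps=1$, then $B=|u|/(4\pi)$.
\end{itemize}
\end{assumption}

\begin{definition}[Bounded solutions]\label{def solution}
A bounded solution of \eqref{eq main} on $[0,T]$ is a nonnegative function $f\in C([0,T];L^1_2)$ such that
$$
\sup_{t\in[0,T]}\left(\|f(t)\|_{L^1_3}+\|f(t)\|_{L^\infty}\right)<\infty,\qquad f(t)=f^0+\int_0^tQ(f(s))\d s\quad\text{in }L^1_2.
$$
It is global if this holds for every $T>0$.
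\end{definition}

The gain and loss terms of such a solution both belong to $L^1_2$, so mass, momentum and energy are conserved. Our first result concerns the classical equation.

\begin{theorem}\label{thm classical}
Let $\eps=0$. There is a constant $C$, depending only on $\gamma$ and $b$, such that under Assumption \ref{assumption} the unique global bounded solution of \eqref{eq main} satisfies
\begin{equation}\label{ineq max principle}
\sup_{t\geq0}\|f(t)\|_{L^\infty}\leq C\,\|f^0\|_{L^\infty}.
\end{equation}
For hard spheres one can take $C=\frac34e^3<15.1$.
\end{theorem}

Existence and uniqueness are well known in this case \cite{MW}, and the new statement is \eqref{ineq max principle}. Our second result concerns bosons.

\begin{theorem}\label{thm bosons}
Let $\eps=1$, let Assumption \ref{assumption} hold, and suppose that
$$
\|f^0\|_{L^\infty}\leq\frac1{105}.
$$
Then \eqref{eq main} has a unique global bounded solution, and
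$$
\sup_{t\geq0}\|f(t)\|_{L^\infty}\leq50\,\|f^0\|_{L^\infty}<\frac12.
$$
As $t\to\infty$, $f(t)$ converges strongly in $L^1_2$ to the bounded Bose-Einstein distribution with the same mass, momentum and energy as $f^0$.
\end{theorem}

For example, the theorem applies to $f^0=\frac1{105}\mathbf 1_E$ for every bounded measurable set $E$ of positive measure, whatever its size or shape.

\begin{remark}[Optimality up to constants]
Take hard spheres and $f^0=M_0\mathbf 1_{\{|v|\leq1\}}$. If $\eps=0$, the limiting Maxwellian has height $\frac{4\pi}3(\frac5{2\pi})^{3/2}M_0$. The best constant in \eqref{ineq max principle} thus lies between $2.97$ and $15.1$. If $\eps=1$, the mass is supercritical as soon as
$$
M_0>\frac{3\zeta(3/2)}{4\pi}\left(\frac{2\pi\zeta(3/2)}{5\zeta(5/2)}\right)^{3/2}=2.38\ldots,
$$
and the solution then blows up in finite time by \cite{EV14}. The best threshold for global boundedness thus lies between $1/105$ and $2.39$. We do not determine these two constants, and our argument does not cover $\gamma\leq0$.
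\end{remark}

The constant in \eqref{ineq max principle} is also uniform with respect to the angular cutoff; see Remark \ref{remark noncutoff}.

Section \ref{sec uniform} contains the core of the argument, a pointwise bound for a truncated equation that does not depend on the truncation. In Section \ref{sec limit} we remove the truncation and prove uniqueness. Section \ref{sec equilibrium} deals with the long-time behaviour and completes the proof of Theorem \ref{thm bosons}.

\section{Uniform estimate of the truncated equation}\label{sec uniform}

The bracket in \eqref{eq main} is invariant under $\sigma\mapsto-\sigma$. When dealing with a general kernel we may therefore assume that $b$ is supported in $\{\theta\leq\pi/2\}$. For hard spheres we keep $b=1/(4\pi)$ on the whole sphere. For $n\geq1$, let $Q_n$ be the operator \eqref{eq main} with the kernel
$$
B_n=\min(|u|,n)^\gamma\,b_n,\qquad b_n=\min(b,n).
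$$
We also set
$$
p=\frac{f}{1+\eps f},\qquad \D_n(f)=\iiint B_n\left(\sqrt{p'p'_*}-\sqrt{pp_*}\right)^2\d\sigma\d v_*\d v,
$$
and write $\D$ for the same quantity with the kernel $B$.

\begin{proposition}[Uniform bounds]\label{prop uniform}
Let Assumption \ref{assumption} hold. Suppose in addition that $f^0\in L^1_4$ and $ce^{-|v|^2}\leq f^0\leq M_0$ for some $c>0$. Let $M$ be chosen in one of the following ways:
\begin{itemize}
\item[(a)] $\eps=0$, and $M=CM_0$ with $C$ large enough, depending only on $\gamma$ and $b$;
\item[(b)] $\eps=0$, hard spheres, and $M>\frac34e^3M_0$;
\item[(c)] $\eps=1$, hard spheres, $M_0\leq1/105$ and $M=50M_0$.
\end{itemize}
Then, for all large $n$, the equation $\partial_tf=Q_n(f)$ has a solution $f\in C^1([0,\infty);L^1_4\cap L^\infty)$ with datum $f^0$, and
$$
0<f(t)\leq M\qquad\text{for all }t\geq0.
$$
On $[0,T]$, the norm $\|f\|_{L^1_3}$ is bounded in terms of $T$, $M$, $\|b\|$ and $\|f^0\|_{L^1_3}$, and $\|f\|_{L^1_4}$ is bounded uniformly in $n$. For hard spheres,
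\begin{equation}\label{ineq long time}
\sup_{t\geq0}\|f(t)\|_{L^1_3}+\int_0^\infty\D_n(f(t))\d t\leq K,
\end{equation}
where $K$ depends only on $M$, a lower bound for $m$ and an upper bound for $\|f^0\|_{L^1_3}$.
\end{proposition}

We first prove two inequalities at fixed time, one for the gain term and one for the loss term, and return to the evolution afterwards. Define
$$
G_\gamma(f,g)(v)=\int_{\R^3}\int_{\Sp}|u|^\gamma f'g'_*\d\mu(\sigma)\d v_*,\qquad \nu(v)=\int_{\R^3}|u|^\gamma f_*\d v_*.
$$
Let $\lambda$ be the rotation-invariant probability measure on orthonormal pairs $(\omega,\omega')\in\Sp\times\Sp$.

For fixed $v$, put $x=v'-v$ and $y=v'_*-v$. Then $x\cdot y=0$ and $v_*-v=x+y$. For fixed $z=x+y$, the measure $\delta(x\cdot(z-x))\d x$ is uniform on the sphere with diameter $[0,z]$ and has total mass $\pi|z|$. Hence $|u|\d\mu(\sigma)\d v_*=\pi^{-1}\delta(x\cdot y)\d x\d y$, which is Carleman's representation. In polar coordinates it gives
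\begin{equation}\label{eq Carleman}
G_\gamma(f,g)(v)=8\pi\int\!\!\int_0^\infty\!\!\int_0^\infty(r^2+s^2)^{\frac{\gamma-1}2}f(v+r\omega)\,g(v+s\omega')\,rs\d r\d s\d\lambda(\omega,\omega').
\end{equation}
The angular integral is controlled by the following classical inequality.

\begin{lemma}[Busemann \cite{Busemann}, Petty \cite{Petty}; see {\cite[Section 9.4]{Gardner}}]\label{lemma Busemann}
Let $L\subset\R^3$ be a star body with a positive continuous radial function. Then
$$
\int_{\Sp}\operatorname{area}(L\cap\omega^\perp)^3\d\mu(\omega)\leq\pi^3\left(\frac{3\operatorname{vol}(L)}{4\pi}\right)^2.
$$
\end{lemma}

Apply the lemma to the body with radial function $\sqrt\psi$. It says that the averages of $\psi$ over great circles have $L^3(\mu)$ norm at most $\|\psi\|_{L^{3/2}(\mu)}$. By H\"older's inequality and density, all nonnegative measurable $\vphi,\psi$ therefore satisfy
\begin{equation}\label{ineq Funk}
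\int\vphi(\omega)\psi(\omega')\d\lambda(\omega,\omega')\leq\|\vphi\|_{L^{3/2}(\mu)}\|\psi\|_{L^{3/2}(\mu)}.
\end{equation}

\begin{lemma}\label{lemma gain}
Let $0\leq f\leq M$ have mass $m$, and put $\rho=(3m/(4\pi M))^{1/3}$. For $0<\gamma\leq1$ and every $v\in\R^3$,
\begin{equation}\label{ineq gain}
G_\gamma(f,f)(v)\leq\frac{24}{(3+\gamma)^2}\,Mm\rho^\gamma.
\end{equation}
If moreover $f\in L^1_3$, then, with an absolute constant $C$,
\begin{equation}\label{ineq weighted gain}
G_1\big(\<\cdot\>^2f,f\big)(v)\leq CM^{2/3}\|f\|_{L^1_3}^{4/3}\<v\>^2.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma gain}]
We use the following elementary fact. If $0\leq h\leq M$ on $(0,\infty)$ and $0<q<\ell$, then
\begin{equation}\label{ineq bathtub}
\int_0^\infty h\,r^{\ell-1}\d r=\frac{MR^\ell}{\ell}\quad\Longrightarrow\quad\int_0^\infty h\,r^{q-1}\d r\leq\frac{MR^q}{q}.
\end{equation}
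To see this, multiply the inequality $(h-M\mathbf 1_{\{r<R\}})(r^{q-\ell}-R^{q-\ell})\leq0$ by $r^{\ell-1}$ and integrate.

Fix $v$, and define $R(\omega)$ by $\int_0^\infty f(v+r\omega)r^2\d r=MR(\omega)^3/3$. Then $\int R^3\d\mu=\rho^3$. Let $q=(3+\gamma)/2\leq2$. Since $r^2+s^2\geq rs$ and $\gamma\leq1$, formulas \eqref{eq Carleman} and \eqref{ineq bathtub} give
$$
G_\gamma(f,f)(v)\leq\frac{8\pi M^2}{q^2}\int R(\omega)^qR(\omega')^q\d\lambda
\leq\frac{8\pi M^2}{q^2}\left(\int R(\omega)^2R(\omega')^2\d\lambda\right)^{q/2}
\leq\frac{8\pi M^2}{q^2}\rho^{2q}.
$$
The second step is Jensen's inequality, and the third is \eqref{ineq Funk}. As $2q=3+\gamma$ and $M\rho^3=3m/(4\pi)$, this is \eqref{ineq gain}.

For \eqref{ineq weighted gain}, let $\psi_j(\omega)=\int_0^\infty f(v+r\omega)r^j\d r$. Since $\<v+r\omega\>^2\leq2\<v\>^2+2r^2$, we get from \eqref{eq Carleman} and \eqref{ineq Funk} that
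$$
G_1\big(\<\cdot\>^2f,f\big)(v)\leq16\pi\left(\<v\>^2\|\psi_1\|_{L^{3/2}}+\|\psi_3\|_{L^{3/2}}\right)\|\psi_1\|_{L^{3/2}}.
$$
By \eqref{ineq bathtub}, $\psi_1^{3/2}\leq CM^{1/2}\psi_2$ and $\psi_3^{3/2}\leq CM^{1/2}\psi_5$. We conclude by noting that $4\pi\int\psi_2\d\mu=m$ and $4\pi\int\psi_5\d\mu=\int|u|^3f_*\d v_*\leq C\<v\>^3\|f\|_{L^1_3}$.
\end{proof}

We turn to the loss term. The entropy is $\Ent(f)=\int_{\R^3}s_\eps(f)\d v$, where
$$
s_0(x)=x-x\log x,\qquad s_1(x)=(1+x)\log(1+x)-x\log x.
$$
Since $s_1\geq s_0$, a datum $0\leq f^0\leq M_0$ of mass $m$ satisfies in both cases
\begin{equation}\label{ineq initial entropy}
\Ent(f^0)\geq m(1-\log M_0).
\end{equation}
It is classical that the entropy bounds the collision frequency from below; see \cite{Arkeryd83}. To keep the energy out of this bound, we use the kernel $|u|^\gamma$ itself as the weight in the Gibbs inequality.

\begin{lemma}\label{lemma loss}
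Let $f\in L^1_2\cap L^\infty$ be nonnegative with mass $m$, and suppose that $\Ent(f)\geq m(1-\log M_0)$. Define $a>0$ by
\begin{equation}\label{def a}
c_\gamma\,e^{3/\gamma}M_0\,a^3=m,\qquad c_\gamma=\int_{\R^3}e^{-|v|^\gamma}\d v,\qquad c_1=8\pi.
\end{equation}
Then $\nu(v)\geq\nu_*$ for every $v\in\R^3$, where
$$
\nu_*=\frac3\gamma\,ma^\gamma\quad\text{if }\eps=0,\qquad\quad\nu_*=2.98\,ma\quad\text{if }\eps=1,\ \gamma=1,\ M_0\leq\frac1{105}.
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma loss}]
Maximising $s_\eps(x)-\beta x$ over $x\geq0$ gives
\begin{equation}\label{ineq Gibbs}
s_0(x)\leq\beta x+e^{-\beta}\quad(\beta\in\R),\qquad s_1(x)\leq\beta x+\sum_{j\geq1}\frac{e^{-j\beta}}{j}\quad(\beta>0).
\end{equation}
Let $z=e^{3/\gamma}M_0$. We apply \eqref{ineq Gibbs} with $x=f(v_*)$ and $\beta=-\log z+|v-v_*|^\gamma/a^\gamma$. By \eqref{def a}, $\int e^{-\beta}\d v_*=m$. If $\eps=0$, integration in $v_*$ yields
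$$
m(1-\log M_0)\leq m\left(-\frac3\gamma-\log M_0\right)+\frac{\nu(v)}{a^\gamma}+m,
$$
which is the claim. If $\eps=1$, then $z\leq e^3/105<1/5$, so $\beta>0$. The terms $j\geq2$ add to the right-hand side the quantity
$$
m\sum_{j\geq2}\frac{z^{j-1}}{j^4}\leq\frac m{16}\,\frac z{1-z}\leq\frac m{64}.
$$
Hence $\nu(v)\geq(3-\frac1{64})ma\geq2.98\,ma$.
\end{proof}

The two lengths in Lemmas \ref{lemma gain} and \ref{lemma loss} are related by
\begin{equation}\label{eq ratio}
\left(\frac\rho a\right)^3=\frac{3c_\gamma e^{3/\gamma}}{4\pi}\,\frac{M_0}{M},\qquad\text{which equals }\ 6e^3\,\frac{M_0}M\ \text{ if }\gamma=1.
\end{equation}
We will also need the weak form of the operator. For any of our kernels,
\begin{equation}\label{eq weak form}
\int_{\R^3}Q(f)\vphi\d v=\frac12\iiint B\,\Gamma_f\,ff_*\,(\vphi'+\vphi'_*-\vphi-\vphi_*)\d\sigma\d v_*\d v,\qquad\Gamma_f=1+\eps f'+\eps f'_*.
\end{equation}

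\begin{proof}[Proof of Proposition \ref{prop uniform}]
\textit{Step 1: local solution and entropy.}
Write $Q_n(f)=A[f]-fL[f]$, where
$$
A[f]=\iint B_nf'f'_*(1+\eps f+\eps f_*)\d\sigma\d v_*,\qquad L[f]=\iint B_n\Gamma_ff_*\d\sigma\d v_*.
$$
The quadratic and cubic parts of $A[f]$ and $fL[f]$ come from bounded multilinear maps on $X=L^1_4\cap L^\infty$. For the $L^1_4$ norm, this follows from the boundedness of $B_n$ and from $\<v'\>\leq\<v\>\<v_*\>$. For the $L^\infty$ norm of $A$, it follows from \eqref{ineq gain}. Thus $\partial_tf=A[|f|]-fL[|f|]$ has a unique maximal solution $f\in C^1([0,T_n);X)$.

By Duhamel's formula, $f(t)\geq c(t)e^{-|v|^2}$, with $c(t)>0$ locally uniformly in $t$. Hence $f$ solves $\partial_tf=Q_n(f)$, and it conserves mass, momentum and energy. The lower bound also gives $|s_\eps'(f)|=|\log p|\leq C(t)\<v\>^2$, which justifies the H-theorem:
\begin{equation}\label{eq H theorem}
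\frac{\d}{\d t}\Ent(f)=\frac14\iiint B_n\,\Pi\,(p'p'_*-pp_*)\log\frac{p'p'_*}{pp_*}\d\sigma\d v_*\d v\geq\D_n(f).
\end{equation}
Here $\Pi=(1+\eps f)(1+\eps f_*)(1+\eps f')(1+\eps f'_*)\geq1$. By \eqref{ineq initial entropy}, Lemma \ref{lemma loss} applies to $f(t)$ for all $t<T_n$.

\medskip
\textit{Step 2: the truncated collision frequency.}
Let $\nu_n(v)=\int\min(|u|,n)^\gamma f_*\d v_*$ and $e_0=\int f^0|v|^2\d v$. If $|v|\leq n/2$ and $|u|>n$, then $|u|\leq2|v_*|$, and so $|u|^\gamma\leq4|v_*|^2/n$. Therefore
$$
\nu_n(v)\geq\nu_*-\frac{4e_0}{n}\qquad\text{for }|v|\leq\frac n2.
$$
If $|v|^2\geq8e_0/m$, at least half of the mass lies in $\{|v_*|\leq|v|/2\}$. Therefore
\begin{equation}\label{ineq nu large v}
\nu_n(v)\geq\frac m2\min\left(\frac{|v|}2,n\right)^\gamma\qquad\text{for }|v|^2\geq\frac{8e_0}m.
\end{equation}
Consequently, for any $\eta>0$ and all large $n$, we have $\nu_n\geq(1-\eta)\nu_*$ on $[0,T_n)\times\R^3$.

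\medskip
\textit{Step 3: the pointwise bound.}
We claim that for large $n$ there is $\vartheta\in[\frac12,1)$ such that, at every time when $f\leq M$,
\begin{equation}\label{ineq barrier}
A[f]\leq\vartheta M\,L[f].
\end{equation}
In all three cases $M\geq2M_0$, so $f^0\leq\vartheta M$. On any interval $[0,t]$ where $f\leq M$, the claim gives $\partial_tf\leq L[f](\vartheta M-f)$, and hence $f\leq\vartheta M$. Since $t\mapsto\|f(t)\|_{L^\infty}$ is continuous, it follows that $f\leq\vartheta M$ on all of $[0,T_n)$. We now prove \eqref{ineq barrier} in each case.

\smallskip
In case (b) we have $L[f]=\nu_n$, and $\rho<2a$ by \eqref{eq ratio}. Lemma \ref{lemma gain} gives
$$
A[f]\leq G_1(f,f)\leq\tfrac32Mm\rho<3Mma=M\nu_*.
$$
The claim follows from Step 2 with $\eta$ small.

\smallskip
In case (c) we have $L[f]=\nu_n+\Lambda$, where $\Lambda=\iint B_nf_*(f'+f'_*)\d\sigma\d v_*$. Since $f'f'_*\leq\frac M2(f'+f'_*)$,
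$$
A[f]\leq(1+M)\,G_1(f,f)+\frac M2\Lambda.
$$
Here $1+M\leq31/21$, and $\rho/a=(6e^3/50)^{1/3}<1.341$ by \eqref{eq ratio}. Hence
$$
(1+M)\,G_1(f,f)\leq\frac{31}{21}\cdot\frac32\cdot1.341\,Mma<2.97\,Mma.
$$
As $\nu_*=2.98\,ma$, the claim again follows from Step 2.

\smallskip
In case (a) we have $L[f]=\|b_n\|\nu_n$. For a kernel $\tilde b$ supported in $\{\theta\leq\pi/2\}$, put
$$
\kappa(\tilde b)=\int_{\Sp}\tilde b\left(\cos^{-3-\gamma}(\theta/2)-1\right)\d\sigma.
$$
By dominated convergence we can fix $k$ such that
\begin{equation}\label{def k}
\kappa\big((b-k)_+\big)\leq\tfrac12\|b_k\|.
\end{equation}
For $n\geq k$, split $b_n=b_k+\tilde b$, so that $0\leq\tilde b\leq(b-k)_+$. We treat the part $\tilde b$ as in \cite{Silvestre}, by bounding $f'$ by $M$ and using the cancellation lemma of Alexandre-Desvillettes-Villani-Wennberg \cite[Lemma 1]{ADVW}. For an integrable kernel, that lemma is the identity
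$$
\iint\Phi(|u|)\,\tilde b\,f'_*\d\sigma\d v_*=\iint\frac{\tilde b}{\cos^3(\theta/2)}\,\Phi\left(\frac{|u|}{\cos(\theta/2)}\right)f_*\d\sigma\d v_*.
$$
The function $\Phi(r)=\min(r,n)^\gamma$ satisfies $\Phi(r/s)\leq s^{-\gamma}\Phi(r)$ for $0<s\leq1$. The right-hand side is therefore at most $(\|\tilde b\|+\kappa(\tilde b))\nu_n$, and
$$
A[f]\leq4\pi k\,G_\gamma(f,f)+M\left(\|\tilde b\|+\tfrac12\|b_k\|\right)\nu_n.
$$
For large $n$ we have $\nu_n\geq\nu_*/2$. Then Lemma \ref{lemma gain} gives $G_\gamma(f,f)\leq2(\rho/a)^\gamma M\nu_n$. By \eqref{eq ratio}, we can choose $C=M/M_0\geq2$, depending only on $\gamma$ and $k/\|b_k\|$, such that $8\pi k(\rho/a)^\gamma\leq\frac14\|b_k\|$. We obtain
$$
A[f]\leq M\left(\|b_n\|-\tfrac14\|b_k\|\right)\nu_n,
$$
which is \eqref{ineq barrier} with $\vartheta=1-\|b_k\|/(4\|b_n\|)$.

\medskip
\textit{Step 4: moments and dissipation.}
This is the usual Povzner argument; see \cite{MW}. Let $E=\<v\>^2+\<v_*\>^2=\<v'\>^2+\<v'_*\>^2$ and $W=E^{3/2}-\<v'\>^3-\<v'_*\>^3\geq0$. Then
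$$
\begin{aligned}
\<v'\>^3+\<v'_*\>^3-\<v\>^3-\<v_*\>^3&\leq\<v\>^2\<v_*\>+\<v\>\<v_*\>^2-W,\\
\<v'\>^4+\<v'_*\>^4-\<v\>^4-\<v_*\>^4&\leq2\<v\>^2\<v_*\>^2.
\end{aligned}
$$
We insert these bounds in \eqref{eq weak form}, and use $1\leq\Gamma_f\leq1+2M$ and $|u|^\gamma\leq\<v\>+\<v_*\>$. This gives
$$
\frac{\d}{\d t}\|f\|_{L^1_3}\leq K_1\|f\|_{L^1_3}-\frac12\iiint B_nff_*W\d\sigma\d v_*\d v,\qquad\frac{\d}{\d t}\|f\|_{L^1_4}\leq K_1\|f\|_{L^1_3},
$$
where $K_1$ depends only on $M$, $\|b\|$ and $\|f^0\|_{L^1_2}$. The moment bounds on $[0,T]$ follow. Together with Step 3 they show that $T_n=\infty$.

Now consider hard spheres, and let $V=(v+v_*)/2$. We have $\<v'\>^2=E/2+|u|V\cdot\sigma$ and $|u||V|\leq E/2$. On the set $\{|V\cdot\sigma|\leq|V|/2\}$, whose $\mu$-measure is at least $1/2$, it follows that $E/4\leq\<v'\>^2\leq3E/4$, and hence $W\geq E^{3/2}/5$. Thus
$$
\frac{\d}{\d t}\|f\|_{L^1_3}\leq\int_{\R^3}\left(K_1-\frac{\nu_n}{20}\right)f\<v\>^3\d v.
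$$
By \eqref{ineq nu large v}, there is $R$, depending only on $K_1$, $m$ and $e_0$, such that $\nu_n\geq20(K_1+1)$ for $|v|\geq R$ and large $n$. The right-hand side is then at most $(K_1+1)\<R\>^3m-\|f\|_{L^1_3}$, so the third moment is bounded uniformly in time.

Finally, \eqref{ineq Gibbs} with $\beta=\<v\>^2$ shows that $\Ent(f(t))\leq\|f^0\|_{L^1_2}+C$. Integrating \eqref{eq H theorem} and using \eqref{ineq initial entropy}, we obtain the rest of \eqref{ineq long time}.
\end{proof}

\section{Removal of the truncation}\label{sec limit}

Both the convergence of the approximations and the uniqueness come from one stability estimate. For the quadratic terms it is the classical estimate in $L^1_2$; see \cite{MW}, and \cite{Lu00,BE,LiLu} for its use with bosons. The additional cubic term is handled by \eqref{ineq weighted gain}. We write $Q_\infty=Q$.

\begin{proposition}[Stability]\label{prop stability}
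Let $1\leq n\leq\infty$. Let $f,g\geq0$ be bounded by $K$ in $L^1_3\cap L^\infty$, and put $h=f-g$. Then
\begin{equation}\label{ineq stability}
\int_{\R^3}\big(Q_n(f)-Q_n(g)\big)\operatorname{sgn}(h)\<v\>^2\d v\leq C\|h\|_{L^1_2},\qquad\|Q_n(f)-Q_n(g)\|_{L^1}\leq C\|h\|_{L^1_2},
\end{equation}
where $C$ depends only on $K$ and $\|b\|$. If also $\|g\|_{L^1_4}\leq K$, then
\begin{equation}\label{ineq truncation error}
\|Q(g)-Q_n(g)\|_{L^1_2}\leq C\delta_n,\qquad\delta_n:=\frac1n+\|b-b_n\|.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop stability}]
We use \eqref{eq weak form} with $\vphi=\operatorname{sgn}(h)\<v\>^2$, and the decomposition
$$
\Gamma_fff_*-\Gamma_ggg_*=\tfrac12\Gamma_f\big[h(f_*+g_*)+h_*(f+g)\big]+\eps gg_*(h'+h'_*).
$$
By symmetry, the two terms in the square bracket give the same contribution. Conservation of energy in a collision implies
$$
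h\,(\vphi'+\vphi'_*-\vphi-\vphi_*)\leq|h|\left(\<v'\>^2+\<v'_*\>^2-\<v\>^2+\<v_*\>^2\right)=2|h|\<v_*\>^2.
$$
These two terms therefore contribute at most
$$
\iiint B\,\Gamma_f|h|(f_*+g_*)\<v_*\>^2\d\sigma\d v_*\d v\leq C\|h\|_{L^1_1}.
$$
The last term is present only for hard spheres. We bound $|\vphi'+\vphi'_*-\vphi-\vphi_*|$ by $2E$, and exchange the primed and unprimed velocities. Its contribution is at most
$$
\iiint B\,gg_*(|h'|+|h'_*|)E\d\sigma\d v_*\d v=4\int_{\R^3}|h|\,G_1\big(\<\cdot\>^2g,g\big)\d v\leq C\|h\|_{L^1_2},
$$
by \eqref{ineq weighted gain}. This proves the first inequality in \eqref{ineq stability}. The second follows from the same decomposition with $|\vphi|\leq1$.

For \eqref{ineq truncation error}, note that $\int_{\Sp}(B-B_n)\d\sigma\leq\|b\||u|^{1+\gamma}/n+\|b-b_n\||u|^\gamma\leq C\delta_nE$. By \eqref{eq weak form}, the left-hand side of \eqref{ineq truncation error} is then at most $C\delta_n\iint gg_*E^2\d v_*\d v$.
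\end{proof}

We can now prove Theorem \ref{thm classical} and the first part of Theorem \ref{thm bosons}. If $f$ and $g$ are two bounded solutions on $[0,T]$, then \eqref{ineq stability} and Gr\"onwall's lemma give
\begin{equation}\label{ineq Gronwall}
\|f(t)-g(t)\|_{L^1_2}\leq e^{Ct}\|f(0)-g(0)\|_{L^1_2}.
\end{equation}
In particular, bounded solutions are unique.

Suppose first that $f^0$ satisfies the additional hypotheses of Proposition \ref{prop uniform}, and let $f_n$ be the solutions constructed there. Write
$$
Q_n(f_n)-Q_\ell(f_\ell)=\big(Q_n(f_n)-Q_n(f_\ell)\big)+\big(Q_n(f_\ell)-Q_\ell(f_\ell)\big).
$$
By Proposition \ref{prop stability}, on $[0,T]$ we have
$$
\frac{\d}{\d t}\|f_n-f_\ell\|_{L^1_2}\leq C\|f_n-f_\ell\|_{L^1_2}+C(\delta_n+\delta_\ell).
$$
Thus $f_n$ converges in $C([0,T];L^1_2)$ to a function $f$, for every $T$. By the same proposition, $Q_n(f_n)\to Q(f)$ in $L^1$, uniformly on $[0,T]$. The bound $0\leq f\leq M$ and the moment bounds pass to the limit. Hence $f$ is a global bounded solution. For hard spheres, Fatou's lemma also gives
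\begin{equation}\label{ineq long time limit}
\sup_{t\geq0}\|f(t)\|_{L^1_3}+\int_0^\infty\D(f(t))\d t\leq K.
\end{equation}

For a general datum, let $M_0=\|f^0\|_{L^\infty}$ and
$$
f^{0,j}=\left(1-\frac1j\right)f^0\,\mathbf 1_{\{|v|\leq j\}}+\frac{M_0}{j}\,e^{-|v|^2}.
$$
These data satisfy the hypotheses of Proposition \ref{prop uniform} with the same $M_0$, and they converge to $f^0$ in $L^1_3$. The corresponding solutions are bounded by $M$, and their third moments are bounded on $[0,T]$ uniformly in $j$. By \eqref{ineq Gronwall} they converge in $C([0,T];L^1_2)$. As above, the limit is a global bounded solution with datum $f^0$. It satisfies $f\leq M$, and \eqref{ineq long time limit} for hard spheres.

Cases (a) and (c) give the stated bounds. In case (b) the solution does not depend on $M$, so we may let $M$ decrease to $\frac34e^3M_0$. \qed

\begin{remark}[Kernels without cutoff]\label{remark noncutoff}
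Let $\eps=0$, and suppose that $b$ is supported in $\{\theta\leq\pi/2\}$ and satisfies only $0<\int_{\Sp}b\,\theta^2\d\sigma<\infty$. Then $\kappa(b)<\infty$, so \eqref{def k} still holds for some $k$. The same $k$ serves for all the kernels $\min(b,n)$ with $n\geq k$. Since the constant in case (a) depends only on $\gamma$ and $k/\|b_k\|$, the corresponding solutions satisfy \eqref{ineq max principle} with one constant. The same is then true of their weak limits as $n\to\infty$.
\end{remark}

\section{Convergence to equilibrium}\label{sec equilibrium}

It remains to prove the last statement of Theorem \ref{thm bosons}.

\begin{proposition}\label{prop equilibrium}
Let $f$ be the solution constructed above in the case $\eps=1$. Then $f(t)$ converges in $L^1_2$, as $t\to\infty$, to
\begin{equation}\label{eq BE}
f_\infty(v)=\frac1{e^{\alpha+|v-v_0|^2/\tau}-1},
\end{equation}
where $\alpha>0$, $\tau>0$ and $v_0\in\R^3$ are determined by the mass, momentum and energy of $f^0$.
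\end{proposition}

The compactness comes from the regularising property of the gain term, discovered by Lions \cite{Lions}. We need only a simple case of it, and include the proof.

\begin{lemma}\label{lemma regularity}
Let $0\leq p\in L^1\cap L^\infty$ and $P=G_0(p,p)$. Then $\|P\|_{H^{1/2}}$ is bounded in terms of $\|p\|_{L^1}$ and $\|p\|_{L^\infty}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma regularity}]
Bobylev's identity (see \cite{ADVW}) states that
$$
\hat P(\xi)=\int_{\Sp}\hat p(\xi^+)\hat p(\xi^-)\d\mu(\sigma),\qquad\xi^\pm=\frac{\xi\pm|\xi|\sigma}2.
$$
By the symmetry $\sigma\mapsto-\sigma$ and the Cauchy-Schwarz inequality,
$$
|\hat P(\xi)|^2\leq4\int_{\{\sigma\cdot\xi\geq0\}}|\hat p(\xi^+)|^2\d\mu\,\int_{\Sp}|\hat p(\xi^-)|^2\d\mu.
$$
The last integral equals
$$
\iint p(x)p(y)\,e^{-i\xi\cdot(x-y)/2}\,\frac{\sin(|\xi||x-y|/2)}{|\xi||x-y|/2}\d x\d y,
$$
so it is at most $C\<\xi\>^{-1}$. For fixed $\sigma$, the map $\xi\mapsto\xi^+$ is injective on $\{\sigma\cdot\xi\geq0\}$, with Jacobian $\frac18(1+\sigma\cdot\xi/|\xi|)\geq\frac18$. Hence $\int\<\xi\>|\hat P|^2\d\xi\leq C\|p\|_{L^2}^2$.
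\end{proof}

\begin{proof}[Proof of Proposition \ref{prop equilibrium}]
Let $t_j\to\infty$. By \eqref{ineq long time limit}, there are times $s_j$ with $s_j-t_j\to0$ and $\D(f(s_j))\to0$. The same bound shows that $Q(f(t))$ is bounded in $L^1_2$, so $f(s_j)-f(t_j)\to0$ in $L^1_2$.

The functions $p_j=f(s_j)/(1+f(s_j))$ are bounded in $L^1_3$, and they satisfy $p_j\leq1/3$ and $2m/3\leq\int p_j\leq m$. For $\delta>0$, we treat the regions $|u|<\delta$ and $|u|\geq\delta$ separately, using the Cauchy-Schwarz inequality on the second. This gives
$$
\iiint\left|p_j'p_{j*}'-p_jp_{j*}\right|\d\mu(\sigma)\d v_*\d v\leq Cm\delta^3+2m\,\delta^{-1/2}\,\D(f(s_j))^{1/2}.
$$
Since $\delta$ is arbitrary, the left-hand side tends to zero. In particular,
$$
\Big(\int_{\R^3}p_j\d v\Big)\,p_j-G_0(p_j,p_j)\to0\qquad\text{in }L^1.
$$
By Lemma \ref{lemma regularity}, the functions $G_0(p_j,p_j)$ are bounded in $H^{1/2}$. They are also bounded in $L^1_2$, so they are precompact in $L^1$. The same is then true of $p_j$, and of $f(s_j)=p_j/(1-p_j)$.

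Since the third moments are bounded, a subsequence of $f(s_j)$ converges in $L^1_2$ to a function $f_\infty\leq1/2$ with the mass, momentum and energy of $f^0$. The function $p=f_\infty/(1+f_\infty)$ satisfies $p'p'_*=pp_*$ almost everywhere. Every nonzero nonnegative solution in $L^1_2$ of this functional equation is a Maxwellian; see \cite{Villani}. As $p\leq1/3$, the function $f_\infty$ has the form \eqref{eq BE} with $\alpha\geq\log3$.

Finally, take $\beta=\alpha+|v-v_0|^2/\tau$ in \eqref{ineq Gibbs}. Equality holds only at $x=f_\infty(v)$. Thus $f_\infty$ is the unique maximiser of $\Ent$ among functions with the same mass, momentum and energy. The limit therefore does not depend on the sequence $t_j$, and the whole trajectory converges.
\end{proof}

This finishes the proof of Theorem \ref{thm bosons}.

\end{document}
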